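\documentclass[12pt]{amsart}
\usepackage{amsmath, amssymb, hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\slb}{\overline{sl}}

\begin{document}

\title[Contact structures of opposite signs]{Contact structures of opposite signs on rational homology 3-spheres}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that on a rational homology 3-sphere other than $S^3$, the Ozsv\'ath--Szab\'o invariant of a positive contact structure pairs trivially with that of any negative contact structure. It follows that $S^3$ is the only integral homology sphere L-space which is symplectically fillable with both orientations, and the only integral homology sphere which is a contact type hypersurface in $\R^4$ with both orientations. The proof rests on a characterization of $S^3$ and the lens spaces by the self-linking numbers of transverse knots.
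\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

The contact topology of a 3-manifold depends strongly on its orientation. The Poincar\'e sphere $\Sigma(2,3,5)$ is Stein fillable, whereas Lisca \cite{lisca} showed that $-\Sigma(2,3,5)$ has no fillable contact structure, and Etnyre and Honda \cite{eh} showed that it has no tight one. Ozsv\'ath and Szab\'o conjectured that every integral homology sphere L-space is a connected sum of Poincar\'e spheres, with either orientation (see \cite{oslect}). Tight structures decompose along connected sums \cite{colin}, so the conjecture predicts that Lisca's theorem is an instance of a general fact:
\begin{quote}
\emph{An integral homology sphere L-space other than $S^3$ is not fillable with both orientations.}
\end{quote}
The conjecture is known for Seifert fibered manifolds \cite{ef1}, for toroidal manifolds \cite{ef2, hrw}, and for boundaries of Mazur manifolds \cite{ct}. For hyperbolic manifolds in general, both the conjecture and this prediction have, to our knowledge, been open. In this paper we prove the prediction.

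All contact structures below are cooriented, and a contact structure on an oriented manifold is understood to be positive. Thus a negative contact structure on $Y$ is a contact structure on $-Y$. Floer homology has coefficients in $\F=\Z/2\Z$. Let $\xi$ and $\eta$ be contact structures on $Y$ and $-Y$, respectively. Their contact invariants \cite{oscontact} are classes $c(\xi)\in\widehat{HF}(-Y)$ and $c(\eta)\in\widehat{HF}(Y)$, to which we can apply the duality pairing
$$\langle-,-\rangle:\widehat{HF}(-Y)\otimes\widehat{HF}(Y)\to\F.$$
The two standard structures on the 3-sphere pair to $1$. Our main result is that this happens on no other rational homology 3-sphere.

\begin{theorem}\label{thm:main}
Suppose $Y$ is a rational homology 3-sphere which is not diffeomorphic to $S^3$. Then
$$\langle c(\xi),c(\eta)\rangle=0$$
for every contact structure $\xi$ on $Y$ and every contact structure $\eta$ on $-Y$.
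\end{theorem}

\begin{corollary}\label{cor:lspace}
Let $Y$ be an L-space other than $S^3$.
\begin{enumerate}
\item There is no Spin$^c$ structure $\mathfrak{s}$ for which both $\widehat{HF}(-Y,\mathfrak{s})$ and $\widehat{HF}(Y,\mathfrak{s})$ contain a nonzero contact invariant.
\item If $Y$ is an integral homology sphere, then for at least one orientation of $Y$ every contact structure has vanishing contact invariant. With this orientation, $Y$ has no weakly symplectically fillable contact structure.
\end{enumerate}
\end{corollary}

Many lens spaces arise by positive integral surgery on $\Sigma(2,3,5)$, but Tange \cite{tange} deduced from \cite{eh} that none arises in this way from $-\Sigma(2,3,5)$. This asymmetry is general as well.

\begin{corollary}\label{cor:surgery}
Let $K_+$ and $K_-$ be knots with irreducible exteriors in an integral homology sphere L-space $Y$. If $K_+$ has a positive integral L-space surgery and $K_-$ has a negative one, then $Y\cong S^3$.
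\end{corollary}

Theorem~\ref{thm:main} also applies to manifolds which are not L-spaces. Mark and Tosun \cite{mt} asked whether a rational homology sphere other than $S^3$ can be a hypersurface of contact type in the standard symplectic $\R^4$. They excluded the Brieskorn spheres, oriented as links of singularities; see \cite{acm} for the opposite orientation. We obtain a restriction which holds for every integral homology sphere.

\begin{corollary}\label{cor:embedding}
Let $Y$ be an integral homology 3-sphere other than $S^3$. Then, for at least one orientation of $Y$, both of the following hold.
\begin{enumerate}
\item $Y$ is not the oriented boundary of a compact domain with contact type boundary in the standard symplectic $\R^4$.
\item No weakly fillable contact structure on $Y$ is supported by a planar open book.
\end{enumerate}
\end{corollary}

We now turn to the geometric statement behind these results. For an oriented knot $K$ in a contact rational homology 3-sphere $(Y,\xi)$, let $\slb_\xi(K)\in\Q\cup\{\infty\}$ be the supremum of the rational self-linking numbers of the transverse representatives of $K$. For a contact structure $\eta$ on $-Y$, the number $\slb_\eta(K)$ is computed in $-Y$. For the standard structures on $S^3$, the inequality of Morton \cite{morton} and Franks--Williams \cite{fw} gives $\slb_\xi(K)+\slb_\eta(K)\leq-2$. In fact this sum is $-2$ times the braid index of $K$, by work of Dynnikov and Prasolov \cite{dp}. We show that the inequality characterizes $S^3$.

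\begin{theorem}\label{thm:sl}
Suppose $Y$ is a rational homology 3-sphere, and $\xi$ and $\eta$ are contact structures on $Y$ and $-Y$, respectively. Then there is an oriented knot $K\subset Y$ with
$$\slb_\xi(K)+\slb_\eta(K)\geq-\frac{2}{|H_1(Y;\Z)|}.$$
If $Y$ is neither $S^3$ nor a lens space, then there is one with $\slb_\xi(K)+\slb_\eta(K)\geq0$.
\end{theorem}

The first bound is sharp on $S^3$ and on every lens space (Example~\ref{ex:lens}). Theorem~\ref{thm:main} follows by combining Theorem~\ref{thm:sl} with the Bennequin type inequality of Hedden \cite{hedden} and Li--Wu \cite{lw}.

To prove Theorem~\ref{thm:sl}, we take an open book supporting $\eta$ and follow the dividing sets of $\xi$ on its pages. Sweeping a fibered knot complement by convex pages is a familiar technique; see for example \cite{eh2}. Closed curves transverse to two contact structures of opposite signs are central to the work of Colin--Firmo \cite{cf} and Massoni \cite{massoni} on taut foliations. Here we record such curves in a finite directed graph, in which every cycle has a weight that computes the sum of the two self-linking numbers. If this sum is always negative, then a certain rewriting procedure on the graph terminates, and this shows that $\pi_1(Y)$ is cyclic.

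We do not prove the conjecture of Ozsv\'ath and Szab\'o itself, and we do not answer the question of Mark and Tosun for a single orientation. Corollary~\ref{cor:lspace} also leaves open the existence of tight structures with vanishing invariant.

\section{Transverse knots in rational homology 3-spheres}\label{sec:knots}

Throughout the paper, $Y$ is an oriented rational homology 3-sphere, $q=|H_1(Y;\Z)|$, and $\xi=\ker\alpha$ and $\eta$ are contact structures on $Y$ and $-Y$, respectively. Transverse knots are positively transverse.

\subsection{Rational self-linking numbers}

We orient every cooriented plane field $\zeta$ by means of the orientation of $Y$, and regard it as a complex line bundle. The bundle $\zeta^{\otimes q}$ has a nowhere vanishing section $\sigma_\zeta$, which is unique up to homotopy because $H^1(Y;\Z)=0$. If a knot $T$ is positively transverse to $\zeta$, then $\zeta|_T$ is identified with the normal bundle of $T$. Choose a nowhere vanishing normal field $\nu$, with push-off $T_\nu$, and set
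$$\ell(T,\zeta)=lk_\Q(T,T_\nu)+\frac1q\deg\left(\sigma_\zeta/\nu^{\otimes q}\right).$$
This does not depend on $\nu$. The rational self-linking numbers of \cite{be} are $sl_\xi(T)=\ell(T,\xi)$ and $sl_\eta(T)=-\ell(T,\eta)$, where the sign comes from the change of orientation. Hence, if $T$ is transverse to both structures, then
\begin{equation}\label{eq:sum}
sl_\xi(T)+sl_\eta(T)=\frac1q\deg\left(\sigma_\xi/\sigma_\eta\right),
\end{equation}
the two sections being compared in the $q$th power of the normal bundle.

Recall from \cite{be} that the transverse push-off of an oriented Legendrian knot $L$ has self-linking number $tb_\Q(L)-rot_\Q(L)$. Every transverse knot is transversely isotopic to such a push-off. We abbreviate
$$s(K)=\slb_\xi(K)+\slb_\eta(K).$$
This number is unchanged when $\xi$ and $\eta$ are isotoped independently of each other.

\begin{lemma}\label{lem:framing}
Suppose $s(K)<0$ for every oriented knot $K$. Then $\xi$ is tight, and no knot has Legendrian representatives for $\xi$ and for $\eta$ with the same contact framing.
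\end{lemma}

\begin{proof}
If $\xi$ were overtwisted, the unknot would have $\slb_\xi=\infty$. If $L$ and $L'$ are representatives of $K$ with the same contact framing, then $tb_\Q(L)+tb_\Q(L')=0$, since the two terms are computed with opposite ambient orientations. Reversing $K$ changes the signs of both rotation numbers. Therefore $s(K)+s(-K)\geq0$, a contradiction.
\end{proof}

\subsection{A bound from knot Floer homology}

An oriented knot $K\subset Y$ induces the Alexander filtration on $\widehat{CF}(Y,\mathfrak{s})$. Let $I_a\subset\widehat{HF}(Y,\mathfrak{s})$ be the image of the homology of the filtration level $a$. For nonzero classes $x\in\widehat{HF}(Y,\mathfrak{s})$ and $y\in\widehat{HF}(-Y,\mathfrak{s})$, put
$$\tau_x(Y,K)=\min\{a\mid x\in I_a\},\qquad
\tau^*_y(Y,K)=\min\{a\mid \langle y,I_a\rangle\neq0\}.$$
We need two results of Li and Wu, which extend those of Hedden \cite{hedden} for null-homologous knots. See also \cite[Sections 1 and 2]{dlw}.

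\begin{theorem}[{\cite[Proposition 2.3 and Theorem 1.1]{lw}}]\label{thm:lw}
We have $\tau_y(-Y,K)=-\tau^*_y(Y,K)$. If $c(\xi)\neq0$, then every Legendrian representative $L$ of $K$ in $(Y,\xi)$ satisfies
$$tb_\Q(L)+rot_\Q(L)\leq2\tau^*_{c(\xi)}(Y,K)-1.$$
\end{theorem}

Let $\bar\xi$ and $\bar\eta$ denote $\xi$ and $\eta$ with their coorientations reversed.

\begin{proposition}\label{prop:bound}
If $\langle c(\xi),c(\eta)\rangle\neq0$, then $\slb_{\bar\xi}(K)+\slb_{\bar\eta}(K)\leq-2$ for every oriented knot $K$.
\end{proposition}

\begin{proof}
The two invariants are nonzero and belong to the same Spin$^c$ structure. If $I_a$ contains $c(\eta)$, then it pairs nontrivially with $c(\xi)$. Together with the first part of Theorem~\ref{thm:lw}, applied to $-Y$, this gives
$$\tau^*_{c(\xi)}(Y,K)\leq\tau_{c(\eta)}(Y,K)=-\tau^*_{c(\eta)}(-Y,K).$$
Reversing a coorientation changes the sign of the rotation number. So the second part of Theorem~\ref{thm:lw} says that
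$$\slb_{\bar\xi}(K)\leq2\tau^*_{c(\xi)}(Y,K)-1,\qquad
\slb_{\bar\eta}(K)\leq2\tau^*_{c(\eta)}(-Y,K)-1.$$
Adding these inequalities proves the proposition.
\end{proof}

\section{Convex pages of an open book of the opposite sign}\label{sec:pages}

In this section and the next one we assume that
\begin{equation}\label{eq:hyp}
s(K)<0\quad\text{for every oriented knot }K\subset Y.
\end{equation}

\subsection{A neighborhood of the binding}

By Giroux \cite{giroux2}, $\eta$ is supported by an open book of $-Y$ with connected binding $B$ and pages of positive genus. Let $t:Y\setminus B\to\R/2\pi\Z$ be its fibration, with $t$ increasing along the Reeb flow of an adapted form for $\eta$. We orient the pages using the coorientation $dt$ and the orientation \emph{of $Y$}, and we orient $B$ as their boundary. Thus it is $-B$ which is positively transverse to $\eta$. The words ``clockwise'' and ``right'' will refer to this orientation of the pages.

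Choose positively oriented cylindrical coordinates $(r,t,z)$ near $B$, with $z\in\R/2\pi\Z$ increasing along $B$. Put $N=\{r\leq1\}$ and $M=Y\setminus\operatorname{int}N$. From now on, a page means a fiber of $t|_M$. Its boundary is oriented by $\partial_z$. Let $V=\ker dt$ be the plane field tangent to the pages.

By the construction of Thurston and Winkelnkemper (see \cite{etnyre}), $\eta$ is isotopic to each member of a family $\eta_\epsilon$, defined for small $\epsilon>0$, with the following properties.
\begin{itemize}
\item On $M$ we have $\eta_\epsilon=\ker(dt+\epsilon\lambda)$, where $\lambda$ is a fixed 1-form.
\item On $N$, the field $-\partial_z$ is positively transverse to $\eta_\epsilon$, and $\partial_r$ is tangent to $\eta_\epsilon$ for $r>0$.
\end{itemize}
Letting $\epsilon$ tend to $0$, we obtain from $\sigma_{\eta_\epsilon}$ a nowhere vanishing section $\sigma_V$ of $V^{\otimes q}$ over $M$.

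Next, isotope $\xi$ so that $B$ is Legendrian, with twisting number $-m<0$ relative to the pages. By the Legendrian neighborhood theorem, we may assume that on a neighborhood of $N$,
\begin{equation}\label{eq:model}
\alpha=\sin x\,dr+r\cos x\,dt,\qquad\text{where }x=mz+t.
\end{equation}
This is the usual model $\sin(mz)\,d(r\cos t)+\cos(mz)\,d(r\sin t)$. The field $\partial_z$ is tangent to $\xi$ throughout $N$, so the pages have Legendrian boundary. The field
$$Z_0=\partial_t-\frac1m\partial_z$$
preserves both $x$ and $\alpha$, and $\alpha(Z_0)=r\cos x$.

\subsection{Layers}

We use two standard facts of convex surface theory. First, consider a tight contact structure on $S\times[0,1]$ for which $S\times\{0,1\}$ is convex, and which has the invariant form \eqref{eq:model} near $\partial S\times[0,1]$. It is isotopic, relative to the boundary, to a finite stack of layers, each of which is either foliated by convex surfaces or is a single bypass attachment \cite{giroux1}, \cite[Section 3.2]{honda2}. Second, a bypass layer differs from a vertically invariant layer only over a disk neighborhood $D$ of the attaching arc. The dividing set meets $D$ in three parallel arcs, and in passing from the bottom to the top these arcs are rotated clockwise by one sixth of a turn \cite[Lemma 3.12]{honda1}. The direction of rotation will matter. It is dictated by edge rounding \cite[Lemma 3.11]{honda1}, as the opposite rotation would produce three dividing circles on the sphere $\partial(D\times[0,1])$.

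\begin{lemma}\label{lem:layers}
After an isotopy of $\xi$ which is fixed near $N$, there are pages $S_0,S_1,\dots,S_k=S_0$, in cyclic order, and a vector field $Z$ on $M$ with $dt(Z)=1$ and $Z=Z_0$ near $\partial M$, with the following properties. Put $f=\alpha(Z)$, and use the flow of $Z$ to identify the layer between $S_{i-1}$ and $S_i$ with a product.
\begin{enumerate}
\item Each $S_i$ is convex, with dividing set $\{f=0\}$ and positive part $\{f>0\}$. Near $S_i$, the sign of $f$ is constant along the flow lines of $Z$.
\item In each layer, either the sign of $f$ is constant along all flow lines, or this holds outside the interior of a disk $D\subset\operatorname{int}S_{i-1}$.
\item In the latter case, $\partial D$ is Legendrian in each page of the layer and crosses $\{f=0\}$ at six points. There are points $a,b,c$, one in each of the three arcs of $\partial D\cap\{f>0\}$ and in counterclockwise order, such that $D\cap\{f\geq0\}$ consists of
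\begin{itemize}
\item at the bottom, a strip containing $a$ and $b$, and a half-disk containing $c$;
\item at the top, a half-disk containing $a$, and a strip containing $b$ and $c$.
\end{itemize}
\end{enumerate}
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:framing}, $\xi$ is tight. Make one page convex, cut $M$ along it, and apply the first fact. We give each dividing page a thin invariant neighborhood.

In a layer foliated by convex pages, choose a smooth family of germs of transverse contact vector fields, equal to $Z_0$ near the boundary. Their values along the pages, rescaled so that $dt(Z)=1$, give a field $Z$ for which $\{f=0\}$ meets each page in its dividing set. The characteristic foliation is transverse to the dividing set. So, by adding a field tangent to that foliation, we can make $Z$ tangent to $\{f=0\}$ without changing $f$.

In a bypass layer, we may assume that $\partial D$ is Legendrian by the Legendrian realization principle \cite[Theorem 3.7]{honda1}, at the cost of inserting layers of the previous kind. Take $Z$ to be the vertical field. Then (3) is a restatement of the second fact.
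\end{proof}

We call the components of $S_i\cap\{f\geq0\}$ \emph{positive regions}, and those of $S_i\cap\{f\leq0\}$ \emph{negative regions}. Recall that the dividing set, oriented as part of the boundary of the positive regions, is positively transverse to $\xi$.

\begin{lemma}\label{lem:disks}
Every region is a disk, whose boundary consists alternately of dividing arcs and arcs of $\partial S_i$.
\end{lemma}

\begin{proof}
Since $\xi$ is tight, no dividing curve bounds a disk in $S_i$. So it suffices to show that every region is a disk. Otherwise some region contains in its interior a simple closed curve which bounds no disk in that region, and hence none in $S_i$.

We claim that there is a nonseparating simple closed curve in $S_i$ disjoint from the dividing set. If the curve just found is separating, then it bounds a subsurface of positive genus disjoint from the connected boundary $\partial S_i$. All dividing curves in this subsurface are closed. If one of them is nonseparating, we take a parallel copy. If all are separating, then one of the complementary pieces has positive genus, and we take a curve there. This proves the claim.

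A nonseparating curve is non-isolating. By the Legendrian realization principle, our curve has a Legendrian representative for $\xi$ whose contact framing is the page framing. Any nonseparating curve on a page also has such a representative for the supported structure $\eta$ (see \cite{etnyre}). This contradicts Lemma~\ref{lem:framing}.
\end{proof}

\section{A weighted graph of transverse curves}\label{sec:graph}

\subsection{Weights of paths}

Fix a Riemannian metric on $Y$ which equals $dr^2+r^2dt^2+dz^2$ near $N$. Let $n_\zeta$ be the positive unit normal of a cooriented plane $\zeta$. For a unit vector $w\neq-n_\zeta$, let $\rho_\zeta$ be the rotation which carries $n_\zeta$ to $w$ along the shortest arc. It maps $\zeta$ to $w^\perp$ and preserves orientations, where $w^\perp$ is cooriented by $w$. Consider the space
$$E=\{w\in TM\mid\ |w|=1,\ \alpha(w)\geq0,\ dt(w)\geq0\}.$$
Comparing the images of $\sigma_\xi$ and $\sigma_V$ in $(w^\perp)^{\otimes q}$ gives a continuous map
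$$\Phi:E\to\R/2\pi\Z,\qquad\Phi(w)=\arg\frac{\rho_\xi\sigma_\xi}{\rho_V\sigma_V}.$$

\begin{definition}
The \emph{weight} $u(\gamma)$ of a path $\gamma$ in $E$ is $-\frac1{4\pi q}$ times the total change of $\Phi$ along $\gamma$.
\end{definition}

The weight is additive under concatenation, and invariant under homotopies in $E$ which fix the endpoints. For a loop, it is invariant under free homotopy, and $-2u(\gamma)=\frac1q\deg(\Phi\circ\gamma)$.

Over the set $M_+=\{f\geq0\}$, linear interpolation retracts each fiber of $E$ to the vector $Z/|Z|$. Therefore paths and homotopies in $M_+$ lift to $E$, and the choice of lift is irrelevant up to homotopy. In particular, the part of $E$ over a positive region is contractible, by Lemma~\ref{lem:disks}.

\begin{lemma}\label{lem:polygon}
Let $P$ be a disk in a negative region, whose boundary consists alternately of arcs of the dividing set and Legendrian arcs transverse to it. The clockwise unit tangent of $\partial P$, interpolated linearly at the corners, is a loop in $E$ of weight $1$.
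\end{lemma}

\begin{proof}
Call this tangent $w$. The clockwise direction on $\partial P$ is the positively transverse direction on the dividing arcs, so $w$ lies in $E$.

For $0<h\leq1$, the form $\alpha_h=(1-h)\alpha-h\,dt$ is negative on $Z$ along $P$. Hence $\alpha_h$ is nowhere zero along $P$ for $0\leq h\leq1$. Moreover $\alpha_h(w)\geq0$. In computing the degree of $\Phi$, we may therefore replace $\xi$ by $-V$, the plane field $V$ with the opposite coorientation. As $P$ is a disk, we may also replace both sections by $e^{\otimes q}$, where $e$ is a unit vector field tangent to $P$.

Let $\phi$ be the angle from $e$ to $w$ in $V$, and let $Jw$ be the rotation of $w$ by $\pi/2$ in $V$. Then $e=\cos\phi\,w-\sin\phi\,Jw$, and $(Jw,n_V)$ is a positive basis of $w^\perp$. Both rotations fix $Jw$, while $\rho_Vw=-n_V$ and $\rho_{-V}w=n_V$. So in this basis
$$\rho_Ve=(-\sin\phi,-\cos\phi),\qquad\rho_{-V}e=(-\sin\phi,\cos\phi).$$
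The angle from the first vector to the second is $\pi+2\phi$. Along the clockwise boundary, $\phi$ changes by $-2\pi$. Thus $\Phi$ changes by $-4\pi q$.
\end{proof}

\subsection{The graph}

We define a finite directed graph $G$. Its vertices are the positive regions of $S_0,\dots,S_{k-1}$. It has two kinds of edges.

Each circle $\partial S_i$ contains $m$ points with $x\in2\pi\Z$, one in each arc of $\partial S_i\cap\{f\geq0\}$. They cut $\partial S_i$ into $m$ arcs, which we direct by $-\partial_z$. These are the \emph{horizontal edges}. We lift each of them to $E$ by its unit tangent $-\partial_z$.

For each layer, and each component $C$ of $(S_{i-1}\setminus\operatorname{int}D)\cap\{f\geq0\}$, there is one \emph{vertical edge}. Here $D$ is empty if the layer is not a bypass layer. The edge is the flow segment of $Z$ from a point of $C$ to $S_i$, lifted to $E$ by $Z/|Z|$.

Choose a base point in $E$ over each positive region, and join the ends of the edges to these base points over the regions. Then every edge path in $G$ determines a homotopy class of paths in $E$, and so has a weight. The point chosen in $C$ does not affect this class, because all flow segments starting in $C$ lie in $M_+$. For two edge paths with the same endpoints, we write
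$$\gamma\sim\gamma'$$
if they have equal weights and are homotopic in $Y$ relative to their endpoints. This relation is compatible with concatenation.

The clockwise boundary of a negative region runs along $\partial S_i$ in the direction $-\partial_z$, and its remaining sides lie in positive regions. It is therefore represented by a closed directed path of horizontal edges. This path is null-homotopic in $Y$, and has weight $1$ by Lemma~\ref{lem:polygon}.

\begin{lemma}\label{lem:realize}
Let $\gamma$ be a closed directed path in $G$ which contains a vertical edge. Then there is an oriented knot $K$ with $s(K)\geq-2u(\gamma)$. In particular, $u(\gamma)>0$.
\end{lemma}

\begin{proof}
We represent $\gamma$ by a piecewise smooth closed curve. Take each vertical edge over a point of the dividing set. Join consecutive edges by running counterclockwise along the boundary of the positive region between them, making at least one full turn. On every smooth piece of this curve we have $\alpha\geq0$ and $dt\geq0$, and on the dividing arcs $\alpha>0$.

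The part of the curve between two consecutive vertical edges lies in a single page. Move it by the flow of $Z$ for a small time, which increases with positive derivative along the joining paths and is constant along each horizontal edge. Adjust the ends of the vertical edges accordingly. The joining paths lie in $M_+$, the page boundaries are Legendrian, and $Z$ is tangent to $\{f=0\}$ near $S_i$. Hence the inequalities above persist. Now $dt>0$ on all pieces except the horizontal edges, on which $\lambda>0$. So, for small $\epsilon$, the form $dt+\epsilon\lambda$ is positive on every piece.

Let $w$ be the unit tangent of the resulting curve, interpolated linearly at the corners. It is a loop in $E$. It differs from $\gamma$ only over $M_+$ and by a slide of the horizontal edges along $\partial M$, so it has weight $u(\gamma)$. Each form $dt+\epsilon'\lambda$ with $0\leq\epsilon'\leq\epsilon$ is nonnegative on $w$. We may therefore replace $V$ and $\sigma_V$ by $\eta_\epsilon$ and $\sigma_{\eta_\epsilon}$ when computing the degree of $\Phi$ along $w$.

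Choose a function $h$ on the parameter circle which has positive derivative outside one of the dividing arcs, and is $C^1$-small. Move the curve by the Reeb flow of $\alpha$ for time $h$. This adds $h'$ to the value of $\alpha$ on the tangent. So every piece becomes positively transverse to $\xi$, and remains positively transverse to $\eta_\epsilon$. The vectors which are positively transverse to both planes form an open convex cone. Hence we can round the corners and perturb the curve to an embedded knot $T$ which is transverse to both. These operations do not change the degree. Along $T$, the rotations $\rho_\zeta$ are homotopic to the projections onto the normal bundle. So \eqref{eq:sum} gives
$$sl_\xi(T)+sl_{\eta_\epsilon}(T)=-2u(\gamma).$$
The last assertion follows from \eqref{eq:hyp}.
\end{proof}

\subsection{Two relations}

The first relation comes from the binding.

\begin{lemma}\label{lem:binding}
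Every horizontal edge $g$ satisfies $g\sim v$, where $v$ is a directed path of $k$ vertical edges.
\end{lemma}

\begin{proof}
Follow the flow line of $Z=Z_0$ from the initial point of $g$ for time $2\pi$. It stays in $\partial M\cap\{x\in2\pi\Z\}$, so it defines a directed path $v$ of $k$ vertical edges. Along it $z$ decreases by $2\pi/m$, so it ends at the terminal point of $g$. The loop $vg^{-1}$ is a meridian of $N$, along which $t$ increases by $2\pi$. In particular it is null-homotopic in $Y$.

Along $\partial N$, the field $\partial_z$ is a section of both $\xi$ and $V$. The degree of $\Phi$ on $vg^{-1}$ is therefore
\begin{equation}\label{eq:three}
q\deg\frac{\rho_\xi\partial_z}{\rho_V\partial_z}
+\deg\frac{\sigma_\xi}{\partial_z^{\otimes q}}
-\deg\frac{\sigma_V}{\partial_z^{\otimes q}}.
\end{equation}
We compute the three terms.

Along $v$, including its endpoints, $\xi=V$ as cooriented planes. So $v$ contributes nothing to the first term. Along $g$ we have $w=-\partial_z$, and hence
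$$\rho_V\partial_z=n_V=\partial_t,\qquad
\rho_\xi\partial_z=n_\xi=\cos x\,\partial_t+\sin x\,\partial_r.$$
Since $(\partial_t,\partial_r)$ is a positive basis of $w^\perp$, the angle from the first vector to the second is $x$. It increases by $2\pi$ along $g^{-1}$. So the first term is $q$.

The second term is $0$, because $\partial_z$ is a nowhere vanishing section of $\xi$ over all of $N$.

For the third term, we may replace $\partial_z$ by the section $\partial_r$ of $V$, which also lies in every $\eta_\epsilon$. Projection along $\partial_z$ identifies $\eta_\epsilon|_N$ with the tangent planes of the meridian disks. It reverses the orientation $r\,dr\wedge dt$, since $-\partial_z$ is positively transverse to $\eta_\epsilon$. Thus, along the meridian, $\partial_r$ has winding number $-1$ relative to a trivialization of $\eta_\epsilon|_N$. This gives $\deg(\sigma_V/\partial_z^{\otimes q})=q$.

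So \eqref{eq:three} equals $q+0-q=0$, and $u(v)=u(g)$.
\end{proof}

The second relation comes from the bypasses. In a bypass layer, let $C_a,C_b,C_c$ be the components of $(S_{i-1}\setminus\operatorname{int}D)\cap\{f\geq0\}$ which contain $a,b,c$, and let $e_a,e_b,e_c$ be the corresponding vertical edges. We call $e_b$ the \emph{exceptional} edge of the layer. A vertical edge of $G$ which is not exceptional is called \emph{regular}.

\begin{lemma}\label{lem:bypass}
Every vertex of $G$ has exactly one incoming and one outgoing regular edge. In each bypass layer the edge $e_c$ is regular, and
$$e_b\sim\kappa\,e_c$$
for some directed path $\kappa$ of horizontal edges, possibly empty.
\end{lemma}

\begin{proof}
At the bottom of the layer, $C_a$ and $C_b$ are joined by a strip. Since regions are disks, $C_a\neq C_b$. The strip at the top shows in the same way that $C_b\neq C_c$. No other components are joined. Hence each positive region, at either end of the layer, contains exactly one component other than $C_b$. This proves the first assertion, which is clear for the other layers. It also shows that $e_c$ is regular.

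Let $\delta$ be the arc of $\partial D$ from $c$ to $b$ which avoids $a$. It runs clockwise, so $D$ lies on its right. It is Legendrian in every page of the layer, so its unit tangents lie in $E$. Let $\delta_-$ and $\delta_+$ be the resulting paths in $E$ at the bottom and the top, with their ends joined to the base points. Sliding $\delta$ through the layer gives a homotopy in $E$
\begin{equation}\label{eq:slide}
\delta_-\,e_b\simeq e_c\,\delta_+.
\end{equation}

At the top, the arc $\delta\cap\{f\leq0\}$ and one side of the strip containing $b$ and $c$ bound a half-disk in $D\cap\{f\leq0\}$. This half-disk lies on the right of $\delta$, so the loop $\delta_+$ represents its clockwise boundary. Thus $\delta_+$ is null-homotopic in $Y$, and $u(\delta_+)=1$ by Lemma~\ref{lem:polygon}.

At the bottom, the arc $\delta\cap\{f\leq0\}$ cuts a negative region into two disks. Let $P$ be the one on its right. The clockwise boundary of $P$ is represented by $\delta_-\kappa$, where $\kappa$ is the directed path of horizontal edges given by the sides of $P$ on $\partial S_{i-1}$. Thus $\delta_-\kappa$ is null-homotopic in $Y$, and $u(\delta_-)+u(\kappa)=1$ by Lemma~\ref{lem:polygon}.

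It now follows from \eqref{eq:slide} that $e_b$ is homotopic to $\kappa e_c$ in $Y$, and that
$$u(e_b)=u(e_c)+1-u(\delta_-)=u(\kappa)+u(e_c).\qedhere$$
\end{proof}

\section{Self-linking numbers and lens spaces}\label{sec:lens}

\begin{proof}[Proof of Theorem~\ref{thm:sl}]
If $s(K)\geq0$ for some $K$, there is nothing to prove. So assume \eqref{eq:hyp}, and let $G$ be the graph of Section~\ref{sec:graph}. We must show that $Y$ is $S^3$ or a lens space, and that $s(K)\geq-2/q$ for some $K$.

By Lemma~\ref{lem:bypass}, the regular edges form a disjoint union of directed cycles which contains every vertex. It follows that every closed directed path $\gamma$ has $u(\gamma)\geq0$. Indeed, otherwise a high power of $\gamma$ followed by one of these cycles would have negative weight, contrary to Lemma~\ref{lem:realize}.

Let $g$ be a horizontal edge. Apply Lemma~\ref{lem:binding} to $g$, and then apply Lemma~\ref{lem:bypass} to each exceptional edge which appears. We obtain a directed path
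$$\theta(g)\sim g$$
which consists of horizontal edges and exactly $k$ regular edges. Extend $\theta$ to paths made of horizontal and regular edges, by letting it fix each regular edge.

We claim that $g$ does not occur in $\theta^j(g)$ for any $j\geq1$. Suppose that $\theta^j(g)=\gamma_1\,g\,\gamma_2$. Since $\theta^j(g)$ and $g$ have the same endpoints, $\gamma_1$ and $\gamma_2$ are closed directed paths, possibly constant. Both have nonnegative weight. At least one of them contains a regular edge, and so has positive weight by Lemma~\ref{lem:realize}. Hence
$$u(g)=u(\theta^j(g))=u(\gamma_1)+u(g)+u(\gamma_2)>u(g),$$
which is absurd. This proves the claim.

Thus the relation ``$g'$ occurs in $\theta(g)$'' has no cycles on the finite set of horizontal edges. For large $j$, the path $\theta^j(g)$ therefore contains no horizontal edge. We have shown:
\begin{equation}\label{eq:terminate}
\text{every horizontal edge is equivalent to a directed path of regular edges.}
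\end{equation}

Fix a positive region $p$ of $S_0$, and let $A$ be the cycle of regular edges through $p$. The page $S_0$ is obtained from the union of $\partial S_0$ and the positive regions by attaching disks, and the positive regions are disks. So every loop in $S_0$ based in $p$ is homotopic to a path made of horizontal edges and their inverses. By \eqref{eq:terminate}, it is homotopic in $Y$ to a closed path made of regular edges and their inverses. Such a path stays in $A$. The inclusion of a page is surjective on fundamental groups, so $A$ generates $\pi_1(Y)$.

Finally, consider the clockwise boundary of a negative region adjacent to $p$. It is a closed directed path of horizontal edges through $p$, it is null-homotopic in $Y$, and it has weight $1$. By \eqref{eq:terminate}, it is equivalent to $A^n$ for some $n\geq1$. Therefore
$$A^n=1\in\pi_1(Y),\qquad u(A)=\frac1n.$$
So $\pi_1(Y)$ is a finite cyclic group, and its order $q$ divides $n$. By Perelman's elliptization theorem (see \cite{morgantian}), $Y$ is $S^3$ or a lens space. Lemma~\ref{lem:realize}, applied to $A$, gives a knot $K$ with $s(K)\geq-2/n\geq-2/q$.
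\end{proof}

\begin{example}\label{ex:lens}
Let $Y$ be $S^3$ or a lens space, and let $\xi$ and $\eta$ be universally tight. The preimage in $S^3$ of a transverse knot $T$ is a transverse link in a standard contact structure, and its self-linking number is $q$ times that of $T$. By \cite{morton, fw}, the maximal self-linking numbers of a link in $S^3$ and of its mirror image add up to at most $-2$. Hence $s(K)\leq-2/q$ for every $K$, and the first bound in Theorem~\ref{thm:sl} is attained.
\end{example}

\section{Contact invariants for the two orientations}\label{sec:applications}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Apply Theorem~\ref{thm:sl} to $\bar\xi$ and $\bar\eta$. Since $Y$ is not $S^3$, either it is a lens space with $q\geq2$, or the second statement of that theorem applies. In both cases there is a knot $K$ with $\slb_{\bar\xi}(K)+\slb_{\bar\eta}(K)\geq-1$. By Proposition~\ref{prop:bound}, $\langle c(\xi),c(\eta)\rangle=0$.
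\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:lspace}]
The spaces $\widehat{HF}(-Y,\mathfrak{s})$ and $\widehat{HF}(Y,\mathfrak{s})$ are one-dimensional and dual to each other, so their nonzero elements pair to $1$. Thus (1) follows from Theorem~\ref{thm:main}.

An integral homology sphere has a single Spin$^c$ structure, which gives the first part of (2). On a rational homology sphere, a weakly fillable contact structure is strongly fillable \cite{oo}. The image $c^+$ of its invariant in $HF^+$ is then nonzero \cite{ghiggini}, and hence so is the invariant itself.
\end{proof}

\begin{example}
For $p\geq2$, the $p-1$ tight contact structures on $L(p,1)$ are Stein fillable and have distinct Spin$^c$ structures \cite{honda1}. The manifold $-L(p,1)$ is also Stein fillable, and by Corollary~\ref{cor:lspace} its contact invariant lies in the one remaining summand. So the two orientations together can occupy every Spin$^c$ structure of an L-space.
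\end{example}

\begin{proof}[Proof of Corollary~\ref{cor:surgery}]
We follow Tange \cite{tange}. The description of the knot Floer homology of L-space knots in \cite{oslens} holds in any integral homology sphere L-space. It shows that $\widehat{HFK}(Y,K_+)$ has rank one in the top Alexander grading, and that $\tau(K_+)$ equals the genus of $K_+$. Since the exterior is irreducible, $K_+$ is fibered \cite{ni}. The equality of $\tau$ and the genus then says that the contact structure on $Y$ supported by $K_+$ has nonzero invariant \cite{oscontact}. The same argument applies to $K_-\subset-Y$. Corollary~\ref{cor:lspace}(2) now gives $Y\cong S^3$.
\end{proof}

For manifolds which need not be L-spaces we use the following consequence of Theorem~\ref{thm:main}.

\begin{proposition}\label{prop:tower}
Let $Y$ be a rational homology 3-sphere. Suppose that $c^+(\xi)\in HF^+(-Y,\mathfrak{s})$ and $c^+(\eta)\in HF^+(Y,\mathfrak{s})$ are both nonzero and both lie in the image of $HF^\infty$. Then $Y\cong S^3$.
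\end{proposition}

\begin{proof}
The complex $CF^-(Y,\mathfrak{s})$ is a finitely generated free graded complex over $\F[U]$, whose homology has rank one. Up to homotopy equivalence, it therefore has a basis $y,a_1,b_1,\dots,a_l,b_l$ in which the only nonzero differentials are $\partial a_i=U^{n_i}b_i$, with $n_i\geq1$. The same elements form a basis of $\widehat{HF}(Y,\mathfrak{s})$.

The map from $\widehat{HF}(Y,\mathfrak{s})$ to $HF^+(Y,\mathfrak{s})$ kills the $b_i$. It sends $y$ to a nonzero element in the image of $HF^\infty$, and it sends the $a_i$ to elements which are independent modulo that image. So the hypothesis on $\eta$ means that
$$c(\eta)\in y+\operatorname{span}(b_1,\dots,b_l).$$
The complex of $-Y$ is the dual complex, in which $\partial b_i^*=U^{n_i}a_i^*$. By the same reasoning,
$$c(\xi)\in y^*+\operatorname{span}(a_1^*,\dots,a_l^*).$$
Hence $\langle c(\xi),c(\eta)\rangle=1$, and Theorem~\ref{thm:main} shows that $Y\cong S^3$.
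\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:embedding}]
Suppose that (1) or (2) fails for a given orientation. In either case we have a fillable contact structure, so its invariant $c^+$ is nonzero. In the first case, $c^+$ lies in the image of $HF^\infty$ by \cite[Corollary 2.2]{mt}. In the second case, $c^+$ lies in the image of $U^d$ for every $d$ by \cite[Theorem 1.2]{oss}, and so again in the image of $HF^\infty$. Since $Y$ has a single Spin$^c$ structure, Proposition~\ref{prop:tower} shows that this cannot happen for both orientations.
\end{proof}

\begin{remark}
The positive and negative contact structures which approximate a taut foliation have invariants which are dual in \emph{reduced} Floer homology; see \cite{kmos, lin}. This is consistent with Theorem~\ref{thm:main}. That pairing passes through the connecting homomorphism $HF^+\to HF^-$, and its degree differs by one from that of the pairing considered here.
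\end{remark}

\end{document}
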